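\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\var}{\operatorname{var}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Robust Chaos in Finite-Range Lattice Models\\ at Zero Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A potential is chaotic when no family of its equilibrium measures converges as the temperature goes to zero. Finite-range examples are known in every dimension $d\geq2$, but it was not known whether chaos can survive all small perturbations. We show that it can. For every $d\geq2$ we construct a nearest-neighbour potential which stays chaotic after adding any finite-range potential of small Lipschitz norm, whatever its range. Potentials with this property are uniformly dense over every alphabet with at least two letters. The construction also gives a uniquely ergodic aperiodic subshift of finite type with the strict boundary property, which answers a question of Mi\c{e}kisz. The main tool is a self-simulating tile set whose macro-tiles carry information without showing it in their tile counts.
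\end{abstract}

\section{Introduction}

A basic question of equilibrium statistical mechanics is which states a system selects when it is cooled. We consider the configuration space $\Sigma^d(\cA):=\cA^{\ZZ^d}$, with $\cA$ finite, and a continuous potential $\varphi:\Sigma^d(\cA)\to\RR$. We write $\mu(\varphi):=\int\varphi\,d\mu$. An \emph{equilibrium measure} for $\beta\varphi$ is a shift-invariant probability measure that maximizes
\[
h(\mu)-\beta\mu(\varphi),
\]
where $h$ is the Kolmogorov--Sinai entropy. As $\beta\to+\infty$, every weak* accumulation point of equilibrium measures is a \emph{minimizing measure}: it minimizes $\mu(\varphi)$ among invariant measures. We call $\varphi$ \emph{chaotic} if no choice of equilibrium measures $(\mu_\beta)_{\beta>0}$ converges as $\beta\to+\infty$.

Van Enter and Ruszel~\cite{vER} found the first chaotic model, with continuous spins. For finite alphabets and locally constant (that is, finite-range) potentials, Br\'emont~\cite{Bremont} proved convergence when $d=1$, and Chazottes and Hochman~\cite{CH} constructed chaotic examples when $d\geq3$. The case $d=2$ was settled by Dalle Vedove Nosaki~\cite{DV}, see also~\cite{BBDT}, and independently by Chazottes and Shinoda~\cite{CS}. Gayral, Sablik and Taati~\cite{GST} then realized every connected compact $\Pi_2$-computable set of measures on $\{0,1\}^\NN$, up to affine homeomorphism, as the set of zero-temperature accumulation points of a bidimensional finite-range model.

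These results leave open whether chaos requires an exact tuning of the interaction. Gayral and Sablik~\cite{GS} constructed models in which arbitrarily small finite-range perturbations turn chaos into convergence and conversely. They call a model \emph{robustly chaotic} if all nearby potentials are chaotic, and they point out that the existence of robust finite-range models is unknown. We prove that robustly chaotic models exist.

Let $\Lambda_r:=\llbracket-r,r\rrbracket^d$ and $\var_r(\psi):=\sup\{|\psi(x)-\psi(y)|:x|_{\Lambda_r}=y|_{\Lambda_r}\}$. We measure perturbations with the norm
\[
\|\psi\|_*:=\|\psi\|_\infty+\sum_{r\geq0}(r+1)^{\kappa}\var_r(\psi),\qquad \kappa:=d(21d)^3 .
\]
We have not tried to optimize $\kappa$. Since the weights are polynomial, $\|\cdot\|_*$ is bounded by a constant times any H\"older or Lipschitz norm.

\begin{theorem}\label{thm:main}
Let $d\geq2$. There exist a finite alphabet $\cA$, a nearest-neighbour potential $\varphi$ on $\Sigma^d(\cA)$, a number $\delta>0$ and a sequence $\beta_k\to+\infty$ with the following properties. Let $\psi$ be any locally constant potential with $\|\psi\|_*<\delta$, and let $\mu_k$ be any equilibrium measure for $\beta_k(\varphi+\psi)$.
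\begin{enumerate}
\item There are two disjoint uniquely ergodic subshifts $X_A$ and $X_B$, depending only on $\psi$, whose invariant measures satisfy
\[
\mu_{2^j-1}\to\nu_A\quad\text{and}\quad\mu_{2^j}\to\nu_B\qquad(j\to+\infty).
\]
In particular $\varphi+\psi$ is chaotic.
\item The ergodic minimizing measures of $\varphi+\psi$ form a Cantor set, and each of them is the limit of a subsequence of $(\mu_k)$.
\item If $\psi$ depends only on the coordinates in $\Lambda_1$, then this Cantor set and the measures $\nu_A,\nu_B$ are the same as for $\psi=0$.
\end{enumerate}
\end{theorem}

The case $d=2$, $\psi=0$ of item 1 gives the main theorem of~\cite{DV}. The same $\delta$ and the same temperatures serve for perturbations of all ranges. In particular, chaos holds on a non-empty open subset of the finite-dimensional space of nearest-neighbour interactions on $\cA$, so convergence is neither generic nor almost sure in that space. The phenomenon does not need a large alphabet, and it occurs close to every potential.

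\begin{theorem}\label{thm:dense}
Let $d\geq2$ and let $\cA$ be any alphabet with at least two letters. The locally constant potentials $\varphi$ that satisfy items 1 and 2 of Theorem~\ref{thm:main}, for some $\delta>0$, are dense for the uniform norm among continuous potentials on $\Sigma^d(\cA)$.
\end{theorem}

The hypothesis $d\geq2$ is necessary by Br\'emont's theorem. Proposition~\ref{prop:sharp} shows that, whatever the potential $\varphi$, one can neither drop the hypothesis that $\psi$ is locally constant nor replace $\|\cdot\|_*$ by the uniform norm. We do not describe the equilibrium measures between the temperatures $\beta_k$, and we leave open whether every accumulation set of~\cite{GST} can be realized robustly.

To prove Theorem~\ref{thm:main} we need aperiodic ground states that resist perturbations, which is an older problem. The Robinson tilings do not resist them~\cite{GQS}. Mi\c{e}kisz~\cite{M97} constructed a non-periodic ground state that is stable under small perturbations of its two-body interaction, and related stability to the \emph{strict boundary property}. This property asks that, for every pattern $p$ of frequency $\omega_p$, the number of occurrences of $p$ in a locally admissible configuration on a finite set $\Lambda$ differ from $\omega_p|\Lambda|$ by at most a constant times the size of the boundary of $\Lambda$. He asks in \cite[Open Problem~1]{M26} whether a uniquely ergodic non-periodic subshift of finite type can have this property for all patterns.

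\begin{theorem}\label{thm:stable}
Let $d\geq2$. There is a uniquely ergodic subshift of finite type $X\subset\Sigma^d(\cA)$ that has the strict boundary property and in which no configuration has a non-zero period. Moreover, there are a nearest-neighbour potential $\varphi$ and $\delta>0$ such that the invariant measure of $X$ is the only minimizing measure of $\varphi+\psi$ for every continuous $\psi$ with $\|\psi\|_*<\delta$.
\end{theorem}

Thus a non-empty open set of Lipschitz potentials on $\Sigma^d(\cA)$ has no periodic minimizing measure. This contrasts with the theorem of Contreras~\cite{Contreras} for expanding maps.

Our argument uses several earlier ideas. The competition between the entropy of large blocks and the cost of the faults between them comes from~\cite{CH}, and is also the mechanism in~\cite{DV}. As in~\cite{GST}, we use non-overlapping blocks and index the ergodic ground states by binary sequences. The hierarchy of blocks comes from the fixed-point method of Durand, Romashchenko and Shen~\cite{DRS}, which was first applied to chaos in~\cite{CS}. The new ingredient is a way to make the number of occurrences of each tile in a macro-tile independent of the computation that the macro-tile performs. It relies on additive masks, in the spirit of the private circuits of Ishai, Sahai and Wagner~\cite{ISW}. A perturbation of finite range then sees only finitely many letters of the sequence that indexes a ground state, and entropy makes the remaining letters oscillate.

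Section~\ref{sec:subshifts} contains the definitions and two standard lemmas. In Section~\ref{sec:construction} we construct the subshift. In Section~\ref{sec:analysis} we estimate energy and entropy and prove the theorems. The Turing machine is described in the appendix.

\section{Subshifts}\label{sec:subshifts}

\subsection{Forbidden patterns and penalties}

The shift acts by $(\sigma^ux)_v=x_{u+v}$. We put $Q_n:=\llbracket0,n-1\rrbracket^d$ and measure distances in $\ZZ^d$ with the supremum norm. All measures are shift-invariant probability measures unless stated otherwise. A \emph{subshift of finite type} (SFT) is a set of configurations defined by finitely many forbidden patterns. A subshift conjugate to an SFT is an SFT. A conjugacy between subshifts is given by a local rule, so it extends to a continuous shift-commuting map between the full shifts, called a \emph{block map}.

\begin{definition}
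A \emph{penalty} for an SFT $Y$ is a locally constant function $\varphi\geq0$ on the full shift such that $Y=\{x:\varphi(\sigma^ux)=0\text{ for all }u\in\ZZ^d\}$.
\end{definition}

\begin{lemma}\label{lem:compare}
Let $\varphi$ be a penalty for $Y$, and let $\chi$ be locally constant and zero on $Y$. There is a constant $C$ such that $\mu(|\chi|)\leq C\mu(\varphi)$ for every $\mu$.
\end{lemma}

\begin{proof}
The compact sets $\{x:\varphi(\sigma^ux)=0\text{ for all }u\in\Lambda_R\}$ decrease to $Y$, so one of them is contained in the open set $\{\chi=0\}$. As $\varphi$ takes finitely many values, $|\chi|\leq C'\sum_{u\in\Lambda_R}\varphi\circ\sigma^u$ for this $R$ and some $C'$. Now integrate.
\end{proof}

\subsection{Entropy}

\begin{lemma}\label{lem:entropy}
Let $F$ be a block map, possibly constant, and let $\xi$ be a measurable function with finitely many values. Suppose that $F(x)$ and $(\xi(\sigma^ux))_{u\in\ZZ^d}$ determine $x$. If $\pi$ gives positive weights of sum at most $1$ to the values of $\xi$, then
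\[
h(\mu)\leq h(F_*\mu)-\int\ln\pi(\xi(x))\,d\mu(x).
\]
\end{lemma}

\begin{proof}
The partitions defined by $F(x)_0$ and by $\xi$ together form a generator. By the Kolmogorov--Sinai theorem and subadditivity (see~\cite{Keller}), $h(\mu)\leq h(F_*\mu)+H(\xi)$, where $H(\xi)$ is the Shannon entropy of $\xi$. Jensen's inequality gives $H(\xi)\leq-\int\ln\pi(\xi)\,d\mu$.
\end{proof}

\subsection{Wang tiles}

A \emph{tile set} is a finite set $T$ in which each tile $t$ has two \emph{colours} $t_j^-$ and $t_j^+$ in each direction $1\leq j\leq d$. Different tiles may have the same colours. Tiles $t$ at $u$ and $t'$ at $u+e_j$ \emph{match} if $t_j^+=t_j'^{\,-}$. A pattern is \emph{valid} if all its adjacent tiles match. The valid configurations form an SFT, with the nearest-neighbour penalty
\begin{equation}\label{eq:phi0}
\varphi_0(x):=\sum_{j=1}^d\one\big[(x_0)_j^+\neq(x_{e_j})_j^-\big].
\end{equation}
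We say that $x$ has a \emph{fault} at $u$ if $\varphi_0(\sigma^ux)>0$.

\section{Main construction}\label{sec:construction}

We construct tile sets $T_0,T_1,\dots$ such that $T_k$ simulates $T_{k+1}$. Each $T_k$ has \emph{cold} tiles, which perform the simulation, and \emph{hot} tiles, which carry entropy and tile large boxes but not the whole lattice.

\subsection{Words, scales and local rules}

Fix $d\geq2$. For Theorems~\ref{thm:main} and~\ref{thm:dense} let $\Omega$ be the set of binary sequences $c=c_1c_2\cdots$ with $c_1=0$. For Theorem~\ref{thm:stable} let $\Omega=\{0^\infty\}$. Let $W_k$ be the set of prefixes $c|_k$ of length $k$ of points of $\Omega$. Let $g_k=g_k(1)g_k(2)\cdots$ be the sequence of binary digits of $k$, starting with the least significant one. For a word or a sequence $c$ with at least $k$ letters, define
\[
\rho_k(c):=\sum_{i=1}^k2^{k-i}\,\one[c_i=g_k(i)]\in\llbracket0,2^k-1\rrbracket .
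\]

The construction depends on two integers $m$ and $n_0$, chosen in Proposition~\ref{prop:rules}. We put
\[
K:=2^{2dm},\qquad n_k:=(10d)^kn_0,\qquad N_k:=2^{n_k},\qquad M_k:=4KN_k,
\]
\[
D_k:=\llbracket0,N_k-1\rrbracket^2\times\llbracket0,M_k-1\rrbracket^{d-2}.
\]
We require $4K\leq N_0$, so that $M_k\leq N_k^2$. Note that $2^k\leq n_k$.

An \emph{assignment} on $D_k$ gives a value in $\mathbb{F}_2^m$ to every edge of $\ZZ^d$ with at least one end in $D_k$. We record the $2d$ values around a site $I$ as a vector $v_I$ of the group $\GG:=(\mathbb{F}_2^m)^{2d}$, whose coordinates are indexed by the pairs $(j,\epsilon)$ with $1\leq j\leq d$ and $\epsilon\in\ZZ/2\ZZ$. The edge from $I-e_j$ to $I$ is stored in coordinate $(j,I_j)$, and the edge from $I$ to $I+e_j$ in coordinate $(j,I_j+1)$. Let $\pr^-_{I,j}$ and $\pr^+_{I,j}$ be the projections on these two coordinates. With this convention
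\begin{equation}\label{eq:parity}
\pr^+_{I,j}=\pr^-_{I+e_j,j}\quad\text{as linear maps on }\GG.
\end{equation}
This remains true when $I+e_j$ is reduced modulo the sides of $D_k$, since they are even. We identify $\GG$ with $\llbracket0,K-1\rrbracket$ through binary expansions. The addition of $\GG$ is written $\oplus$, while $a+1$ denotes the successor of $a$ modulo $K$.

A \emph{system of rules} of level $k$ is a family of sets $V_I^c\subset\GG$, for $c\in W_k$ and $I\in D_k$. A \emph{$c$-solution} is an assignment with $v_I\in V_I^c$ for every $I\in D_k$.

\subsection{The tile sets}\label{sec:tiles}

Given a system of rules of level $k$, we define a tile set $T_k=C_k\sqcup H_k$. Every tile $t$ has a \emph{word} $c(t)\in W_k$, which is written in each of its colours.

\medskip\noindent\textbf{Hot tiles.} The set $H_k$ consists of the triples $(c,i,y)$ with $c\in W_k$, $0\leq i<N_k$ and $y\in\{0,1\}^{n_k^2\rho_k(c)}$. The colour $t_1^+$ of such a tile is $(c,\text{hot},i+1)$, where $i+1$ is not reduced modulo $N_k$. All its other colours are $(c,\text{hot},i)$. The \emph{label} $y$ does not appear in the colours.

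\medskip\noindent\textbf{Cold tiles.} These come in \emph{cells} of $4\times4$ tiles, lying in the plane of the first two directions. A cell has parameters $c\in W_k$, $I\in D_k$ and $a,b,z\in\GG$. Its tiles are indexed by $s=(s_1,s_2)\in\llbracket0,3\rrbracket^2$. Every colour consists of an address and a signal.

The \emph{address} of the tile $s$ is $(c,I,s)$. Its negative faces show this address, and each positive face shows the address expected of the next tile. Inside a cell only $s$ changes. On leaving the cell in direction $1$, the index $s_1$ returns to $0$, and $I$ becomes $I+e_1$ if $a=K-1$ and is unchanged otherwise. The rule in direction $2$ is the same with $s_2$, $e_2$ and $b$. In a direction $j\geq3$ the next address is $(c,I+e_j,s)$. Here $I$ is always reduced modulo the sides of $D_k$.

Each row of the cell meets five faces orthogonal to $e_1$, and each column meets five faces orthogonal to $e_2$. Their \emph{signals} are as follows, where a dot is a blank signal.
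\[
\begin{array}{c|ccccc}
\text{row}&\multicolumn{5}{c}{\text{from left to right}}\\\hline
s_2=0&\alpha&\omega&\cdot&b&\alpha'\\
s_2=1&z_L&z&z&z&z_R\\
s_2=2&a&a&a&a&a+1\\
s_2=3&b&b&b&b&b
\end{array}
\qquad
\begin{array}{c|ccccc}
\text{column}&\multicolumn{5}{c}{\text{from bottom to top}}\\\hline
s_1=0&\cdot&\cdot&\cdot&\cdot&\cdot\\
s_1=1&z_D&z&z&z&z_U\\
s_1=2&b&b&b&b&b+1\\
s_1=3&a&a&a&a&a
\end{array}
\]
The three bits are
\[
\alpha:=\one[a=0,\ b=0],\qquad\alpha':=\one[a=K-1,\ b=0],\qquad\omega:=\one[z\in V_I^c].
\]
With $\sharp$ a new symbol, the remaining signals are
\[
z_L:=\begin{cases}z&a>0,\\(\sharp,\pr^-_{I,1}z)&a=0,\end{cases}
\qquad
z_R:=\begin{cases}z\oplus a\oplus(a+1)&a<K-1,\\(\sharp,\pr^+_{I,1}(z\oplus a))&a=K-1,\end{cases}
\]
and $z_D,z_U$, given by the same formulas with $b$ in place of $a$ and direction $2$ in place of direction $1$. In a direction $j\geq3$, the tile $s=(1,1)$ shows $\pr^\pm_{I,j}z$ on its two faces, the tile $s=(2,2)$ shows $(a,b)$ on both, and the other tiles show blanks.

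A cold tile is identified with the list of its colours. The set $C_k$ consists of all tiles with $s\neq(0,0)$ obtained from some value of the parameters, together with, for each address $(c,I,(0,0))$, the three tiles with $(\alpha,\omega)\neq(1,0)$. Hot and cold tiles never match. Since $K$ is fixed, $\ln|C_k|=O(n_k)$.

The essential feature is that no tile sees $a$, $b$ and $z$ together. Once $c$ and $I$ are fixed, the tile $s$, including the addresses it shows, depends only on the following quantities.
\begin{equation}\label{eq:views}
\begin{array}{c|cccc}
&s_1=0&s_1=1&s_1=2&s_1=3\\\hline
s_2=0&(\alpha,\omega)&(b,z)&b&(a,b)\\
s_2=1&(a,z)&z&(b,z)&(a,z)\\
s_2=2&a&(a,z)&(a,b)&a\\
s_2=3&b&(b,z)&b&(a,b)
\end{array}
\end{equation}

The next proposition says that the rules of level $k$ can describe the tiles of level $k+1$. It is an instance of the fixed-point method of~\cite{DRS}, and it is proved in the appendix.

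\begin{proposition}\label{prop:rules}
One can choose $m$, $n_0$ and the rules of all levels so that, for every $k\geq0$ and $c\in W_k$, there is a bijection $t\mapsto(v_I(t))_{I\in D_k}$ from $\{t\in T_{k+1}:c(t)|_k=c\}$ onto the set of $c$-solutions, with the following properties.
\begin{enumerate}
\item The values on the edges leaving $D_k$ through its face $\pm j$ form an encoding of $t_j^\pm$. This encoding is injective and is the same for both signs.
\item If $I$ lies on the face $\pm j$ of $D_k$, then $v_I(t)$ depends only on $t_j^\pm$. If $I$ lies on two faces, then $v_I(t)=0$.
\end{enumerate}
\end{proposition}

\subsection{Balanced macro-tiles}

For $t\in T_{k+1}$ we define the \emph{macro-tile} $S_k(t)$, a pattern on $Q_{M_k}$. For each $I\in D_k$ and $a,b\in\GG$, place the cell with parameters
\[
c=c(t)|_k,\quad I,\quad a,\quad b,\quad z=v_I(t)\oplus a\oplus b
\]
with its tile $s=(0,0)$ at the site
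\begin{equation}\label{eq:position}
(4KI_1+4a,\ 4KI_2+4b,\ I_3,\dots,I_d).
\end{equation}
If $\alpha=1$, then $z=v_I(t)\in V_I^c$ and so $\omega=1$. Hence all the tiles used belong to $C_k$. The map $S_k$ is injective.

\begin{lemma}\label{lem:macro}
The macro-tiles have the following properties.
\begin{enumerate}
\item (Simulation.) Each $S_k(t)$ is valid. The patterns $S_k(t)$ and $S_k(t')$ match in direction $j$ if and only if $t$ and $t'$ do.
\item (Recognition.) Two overlapping occurrences of macro-tiles coincide. In a valid $T_k$-pattern on a box, every site at distance at least $2M_k$ from the complement lies in a macro-tile, and these macro-tiles lie on one grid of mesh $M_k$.
\item (Margin.) The tiles of $S_k(t)$ along its face $\pm j$ depend only on $t_j^\pm$. Those along two faces depend only on $c(t)$.
\item (Balance.) The number of occurrences of a given tile in $S_k(t)$ depends on $t$ only through $c(t)|_k$.
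\end{enumerate}
\end{lemma}

\begin{proof}
Call $v=z\oplus a\oplus b$ the \emph{content} of a cell. Consider two cells with the same word and with contents $v,v'$, whose positions \eqref{eq:position} are consecutive in direction $j$ modulo $M_k$. We claim that they match if and only if
\begin{equation}\label{eq:match}
\begin{cases}v=v'&\text{when both have the same index }I,\\
\pr^+_{I,j}v=\pr^-_{I+e_j,j}v'&\text{when their indices are $I$ and $I+e_j$.}\end{cases}
\end{equation}
Only the signals involving $z$ need to be compared. For $j=1$ and $a<K-1$ they are $v\oplus(a+1)\oplus b$ and $v'\oplus(a+1)\oplus b$. For $j=1$ and $a=K-1$ they are $(\sharp,\pr^+_{I,1}(v\oplus b))$ and $(\sharp,\pr^-_{I+e_1,1}(v'\oplus b))$, and the mask $b$ cancels by \eqref{eq:parity}. The case $j=2$ is symmetric. For $j\geq3$ the mask $a\oplus b$ cancels in the same way.

\emph{Items 1 and 3.} These follow from \eqref{eq:match} and Proposition~\ref{prop:rules}, since every colour of a tile contains its word.

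\emph{Item 2.} If two macro-tiles share a site, the address of that site shows that they share its whole cell. The cell shows $I,a,b$, which give its position in each macro-tile. So the two occurrences coincide.

Now take a valid pattern on a box containing a site as in the statement. Its tiles are all hot or all cold. A valid row of hot tiles has length at most $N_k$, so they are all cold. They have the same word $c$, and their addresses cut the pattern into $4\times4$ squares, except near the boundary.

In each square, column 3 and row 2 carry a single value $a$, column 2 and row 3 carry a single value $b$, and row 1 and column 1 carry a single value $z$. A step to the next square in direction 1 replaces $a$ by $a+1$, keeps $b$, and increases $I_1$ exactly when $a$ returns to $0$. Direction 2 is symmetric. A step in a direction $j\geq3$ keeps $(a,b)$ and increases $I_j$. Hence the position \eqref{eq:position} shown by a square differs from its true position by a vector that is constant modulo $M_k$. This defines the grid.

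In a square that has complete neighbours, the bit $\alpha$ and the presence of $\sharp$ in $z_L$ and $z_D$ are imposed by those neighbours, and they agree with the tables. So the square is a cell. Consider the cube of the grid containing the given site. By \eqref{eq:match}, its cells of index $I$ have a common content $v_I$, and these vectors form an assignment. In the cell with $a=b=0$ we have $\alpha=1$, hence $\omega=1$, that is, $v_I\in V_I^c$. So the assignment is a $c$-solution, and the cube is a macro-tile by Proposition~\ref{prop:rules}.

\emph{Item 4.} Fix $c$ and $I$, and let $(a,b)$ run through $\GG^2$, with $z=v_I(t)\oplus a\oplus b$. Each of the pairs $(a,b)$, $(a,z)$ and $(b,z)$ takes every value in $\GG^2$ exactly once. The pair $(\alpha,\omega)$ equals $(1,1)$ once, equals $(0,1)$ exactly $K|V_I^c|-1$ times, and equals $(0,0)$ in all other cells. None of these counts depends on $v_I(t)$. We conclude by \eqref{eq:views}.
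\end{proof}

\subsection{The subshift of finite type}

Let $X\subset\Sigma^d(T_0)$ be the set of valid configurations, with the penalty $\varphi_0$ of \eqref{eq:phi0}. For $t\in T_k$, applying $S_{k-1},\dots,S_0$ in turn gives a valid $T_0$-pattern, which determines $t$. We call it a \emph{$k$-block}, with word $c(t)$. Two $k$-blocks match exactly when their tiles do. The side of a $k$-block is $\ell_k:=M_0\cdots M_{k-1}$, with $\ell_0=1$. For $k\geq1$ we have $N_{k-1}\leq\ell_k\leq N_k^{2/(10d-1)}$ and $M_k\leq N_{k-1}^{20d}$. Therefore
\begin{equation}\label{eq:growth}
\ell_k^{2d+1}\leq N_k,\qquad\ell_{k+1}\leq\ell_k^{21d},\qquad n_k^3=o(\ell_k).
\end{equation}
An occurrence of a $k$-block is \emph{surrounded} if it is the centre of an array of $3^d$ matching $k$-blocks.

\begin{lemma}\label{lem:blocks}
Let $x\in\Sigma^d(T_0)$. Two overlapping $k$-blocks in $x$ coincide. If $x$ has no fault in $u+\Lambda_{R+4\ell_k}$, then $u+\Lambda_R$ is covered by matching $k$-blocks lying on one grid. In particular, if there is no fault in $u+\Lambda_{5\ell_k}$, then $u$ lies in a surrounded $k$-block.
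\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being clear. If two $(k+1)$-blocks overlap, then their $k$-blocks at a common site coincide. So they overlap as macro-tiles of a $T_k$-pattern, and they coincide by Lemma~\ref{lem:macro}.

Suppose that there is no fault in $u+\Lambda_{R+4\ell_{k+1}}$. As $4\ell_k\leq\ell_{k+1}$, the cube $u+\Lambda_{R+3\ell_{k+1}}$ is covered by $k$-blocks forming a valid $T_k$-pattern on a box. Items 1 and 2 of Lemma~\ref{lem:macro} then give the $(k+1)$-blocks that cover $u+\Lambda_R$.
\end{proof}

For any $x\in\Sigma^d(T_0)$, the blocks containing the origin are nested, and their words extend one another. Let $\mathbf c(x)\in\Omega$ be the union of these words, completed by zeros if it is finite.

If $x\in X$, its $k$-blocks match and form a unique grid for every $k$. Hence every period of $x$ lies in $\bigcap_k\ell_k\ZZ^d=\{0\}$. It also follows that $\mathbf c$ is continuous and shift-invariant on $X$. Thus $X$ is the disjoint union of the subshifts
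\[
X_c:=\{x\in X:\mathbf c(x)=c\},\qquad c\in\Omega.
\]
Each $X_c$ is non-empty: take a limit point of $k$-blocks with words $c|_k$, centred at the origin.

\section{Analysis of the zero-temperature limit}\label{sec:analysis}

\subsection{Energy and entropy estimates}

Constants denoted by $C$ never depend on $k$, $r$, $c$, $\mu$ or $\psi$. For a finite $\Lambda\subset\ZZ^d$, let $\partial\Lambda$ be the set of its sites that have a neighbour outside $\Lambda$.

\begin{lemma}\label{lem:sum}
Let $\psi:\Sigma^d(T_0)\to\RR$ depend only on the coordinates in $\Lambda_r$. There is a locally constant function $\bar\psi:\Omega\to\RR$ such that, for every $x$ and every finite $\Lambda$,
\[
\Big|\sum_{u\in\Lambda}\big(\psi-\bar\psi\circ\mathbf c\big)(\sigma^ux)\Big|\leq C(r+1)^\kappa\|\psi\|_\infty\Big(|\partial\Lambda|+\sum_{u\in\Lambda}\varphi_0(\sigma^ux)\Big).
\]
If $r\leq1$, then $\bar\psi$ is constant.
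\end{lemma}

\begin{proof}
Let $k$ be the least integer with $\ell_k\geq r$. Consider a surrounded $(k+1)$-block with tile $t$. By the margin property, $t$ determines the layer of $k$-blocks around it. So the sum of $\psi(\sigma^ux)$ over the sites $u$ of the block is a function $\Psi(t)$.

In a surrounded $(k+2)$-block with tile $t'$, all the $(k+1)$-blocks are surrounded. The sum of $\psi(\sigma^ux)$ over this block is therefore the sum of $\Psi$ over the tiles of $S_{k+1}(t')$. By the balance property, it depends only on $c(t')|_{k+1}$. We write it as $\ell^d\bar\psi(c)$, where $\ell:=\ell_{k+2}$ and $c$ is any point of $\Omega$ extending $c(t')|_{k+1}$. Since every $X_c$ is non-empty, this defines $\bar\psi$ on all of $\Omega$, and $|\bar\psi|\leq\|\psi\|_\infty$. If $r\leq1$, then $k=0$ and $\bar\psi$ depends only on $c_1=0$.

The surrounded $(k+2)$-blocks contained in $\Lambda$ are disjoint, and each contributes zero to the sum in the statement. By Lemma~\ref{lem:blocks}, every other site of $\Lambda$ is within distance $5\ell$ of $\partial\Lambda$ or of a fault in $\Lambda$. This gives the inequality with the factor $2(10\ell+1)^d\|\psi\|_\infty$. Finally, $\ell$ is bounded if $k\leq1$. If $k\geq2$, then $\ell_{k-1}<r$, and $\ell\leq r^{(21d)^3}$ by \eqref{eq:growth}.
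\end{proof}

Integrating over larger and larger cubes gives
\begin{equation}\label{eq:ranger}
|\mu(\psi)-\mu(\bar\psi\circ\mathbf c)|\leq C(r+1)^\kappa\|\psi\|_\infty\,\mu(\varphi_0).
\end{equation}
In particular, each $X_c$ has a unique invariant measure $\nu_c$, and $\bar\psi(c)=\nu_c(\psi)$. We use this formula to define $\bar\psi$ for every continuous $\psi$. The map $c\mapsto\nu_c$ is a homeomorphism from $\Omega$ onto the set of ergodic measures of $X$.

To treat other alphabets, let $Y\subset\Sigma^d(\cA)$ be any subshift conjugate to $X$, and let $\varphi$ be any penalty for $Y$. Let $F:\Sigma^d(\cA)\to\Sigma^d(T_0)$ and $G:\Sigma^d(T_0)\to\Sigma^d(\cA)$ be block maps extending the conjugacy and its inverse. When working with $Y$, we keep the notation $X_c$, $\nu_c$, $\mathbf c$, $\bar\psi$ for $G(X_c)$, $G_*\nu_c$, $\mathbf c\circ F$, $\overline{\psi\circ G}$. Put
\[
\theta_k:=\frac{n_k^2\ln2}{\ell_k^d}.
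\]

\begin{lemma}\label{lem:estimates}
There are a constant $C_0$ and a sequence $\epsilon_k\to0$, depending on $Y$ and $\varphi$, such that the following hold on $\Sigma^d(\cA)$ for $k\geq1$.
\begin{enumerate}
\item For every $\mu$ and every $\psi$ with $\|\psi\|_*<\infty$,
\[
|\mu(\psi)-\mu(\bar\psi\circ\mathbf c)|\leq C_0\|\psi\|_*\,\mu(\varphi).
\]
\item For every $\mu$,
\[
h(\mu)\leq\theta_k\big(\mu(\rho_k\circ\mathbf c)+\epsilon_k\big)+C_0n_k\ell_k^d\,\mu(\varphi).
\]
\item For every $c\in\Omega$ there is a measure $\eta$ such that
\[
h(\eta)\geq\theta_k(\rho_k(c)-\epsilon_k),\qquad\eta(\varphi)\leq C_0\ell_k^{-2d-2},
\]
and $|\eta(\psi)-\bar\psi(c)|\leq C_0\|\psi\|_*\ell_k^{-2d-2}$ whenever $\bar\psi$ depends only on the first $k$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
We first take $Y=X$ and $\varphi=\varphi_0$. We drop the index $k$ from $n_k$, $N_k$ and $\ell_k$.

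\emph{Item 1.} Let $\psi^{(r)}(x)$ be the value of $\psi$ at the configuration equal to $x$ on $\Lambda_r$ and to a fixed letter elsewhere. Then $\psi=\psi^{(0)}+\sum_{r\geq1}(\psi^{(r)}-\psi^{(r-1)})$. The term of index $r$ depends only on $\Lambda_r$ and is bounded by $\var_{r-1}(\psi)$. Apply \eqref{eq:ranger} to each term and sum.

\emph{Item 2.} Define $\xi(x)$ as follows. It is the tile $t\in T_k$ if the origin is the lower corner of a $k$-block with tile $t$. It is a symbol $*$ if the origin is another site of a $k$-block. It is the letter $x_0$ if the origin lies in no $k$-block. The translates of $\xi$ determine $x$. We apply Lemma~\ref{lem:entropy} with a constant block map and the weights
\[
\pi(*)=1-\ell^{-d},\qquad\pi(x_0)=\frac1{2\ell^d|T_0|},\qquad\pi(t)=\frac{2^{-n^2\rho_k(c(t))}}{2\ell^dZ},
\]
where $Z:=\sum_{t\in T_k}2^{-n^2\rho_k(c(t))}$. We have $1\leq Z\leq|C_k|+2^kN$, so $\ln(2\ell^dZ)=O(n)$. Since $k$-blocks are disjoint, the probability that $\xi$ is a tile with word $w$ is at most $\ell^{-d}\mu\{\mathbf c|_k=w\}$. By Lemma~\ref{lem:blocks}, the probability that $\xi$ is a letter is at most $(10\ell+1)^d\mu(\varphi_0)$. Hence
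\[
h(\mu)\leq\frac2{\ell^d}+\theta_k\,\mu(\rho_k\circ\mathbf c)+\frac{Cn}{\ell^d}+Cn\ell^d\mu(\varphi_0).
\]
This proves item 2, because $n\ell^{-d}=o(\theta_k)$.

\emph{Item 3.} For each $u\in\ZZ^d$, place on $\ell u+Q_\ell$ the $k$-block of the hot tile $(c|_k,\ u_1\bmod N,\ y_u)$, where the labels $y_u$ are independent and uniform. Let $\eta$ be the average of the finitely many translates of the law of this configuration. Then $h(\eta)=\theta_k\rho_k(c)$, and $\mathbf c|_k=c|_k$ almost surely. Faults occur only on the hyperplanes where the counter returns to $0$. So $\eta(\varphi_0)\leq(N\ell)^{-1}\leq\ell^{-2d-2}$ by \eqref{eq:growth}. The last assertion follows from item 1.

\emph{General $Y$ and $\varphi$.} By Lemma~\ref{lem:compare},
\[
F_*\mu(\varphi_0)\leq C\mu(\varphi)\qquad\text{and}\qquad\mu\{x:(GFx)_0\neq x_0\}\leq C\mu(\varphi).
\]
If $\psi$ depends only on $\Lambda_r$, it follows that
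\[
|\mu(\psi)-F_*\mu(\psi\circ G)|\leq C(2r+1)^d\|\psi\|_\infty\,\mu(\varphi).
\]
We also have $\|\psi\circ G\|_*\leq C\|\psi\|_*$ for every $\psi$. Decomposing $\psi$ as above and applying the first case to $F_*\mu$ and $\psi\circ G$, we obtain item 1.

Next let $\xi(x)=x_0$ if $(GFx)_0\neq x_0$, and $\xi(x)=*$ otherwise. Lemma~\ref{lem:entropy}, with weight $1-\ell^{-d}$ on $*$ and $\ell^{-d}/|\cA|$ on each letter, gives
\begin{equation}\label{eq:transfer}
h(\mu)\leq h(F_*\mu)+2\ell^{-d}+Cn\,\mu(\varphi).
\end{equation}
Item 2 follows by applying the first case to $F_*\mu$.

For item 3 we use $G_*\eta$, with $\eta$ as above. Lemma~\ref{lem:compare} gives $G_*\eta(\varphi)\leq C\eta(\varphi_0)$. Inequality \eqref{eq:transfer}, with the roles of $X$ and $Y$ exchanged, gives $h(G_*\eta)\geq h(\eta)-o(\theta_k)$. Finally $G_*\eta(\psi)=\eta(\psi\circ G)$, to which the first case applies.
\end{proof}

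\subsection{Proofs of the theorems}

The following statement contains Theorem~\ref{thm:main}, which is the case $Y=X$, $\varphi=\varphi_0$.

\begin{theorem}\label{thm:final}
Let $\Omega=\{c:c_1=0\}$, let $Y$ be a subshift conjugate to $X$, and let $\varphi$ be a penalty for $Y$. Then items 1 and 2 of Theorem~\ref{thm:main} hold with $\delta:=1/(2C_0)$ and $\beta_k:=\ell_k^{d+1}$. If $Y=X$, item 3 holds as well.
\end{theorem}

\begin{proof}
Let $\psi$ be locally constant with $\|\psi\|_*<\delta$. By item 1 of Lemma~\ref{lem:estimates}, every $\mu$ satisfies
\begin{equation}\label{eq:penalization}
\mu(\varphi+\psi)\geq\mu(\bar\psi\circ\mathbf c)+\tfrac12\mu(\varphi).
\end{equation}
The function $\bar\psi$ is locally constant. Let $e$ be its minimum and $E\subset\Omega$ the set where this minimum is attained. Then $E$ is a non-empty finite union of cylinders, and $\bar\psi\geq e+\gamma$ outside $E$ for some $\gamma>0$. By \eqref{eq:penalization}, the ergodic minimizing measures of $\varphi+\psi$ are exactly the $\nu_c$ with $c\in E$. They form a Cantor set.

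For a binary sequence $g$, define $P(g)\in E$ one letter at a time: take the next letter of $g$ whenever the resulting word is a prefix of a point of $E$, and take the other letter otherwise. The map $P$ is continuous and is the identity on $E$. The points $P(0^\infty)$ and $P(1^\infty)$ are the least and the greatest elements of $E$ in lexicographic order, so they are distinct. Put $c^k:=P(g_k)$. By the definition of $\rho_k$, the word $c^k|_k$ is the only maximizer of $\rho_k$ among the prefixes of length $k$ of points of $E$.

Let $k$ be large enough that $\bar\psi$ depends only on the first $k$ letters. We compare $\mu_k$ with the measure given by item 3 of Lemma~\ref{lem:estimates} for $c=c^k$. Since $\beta_k\ell_k^{-2d-2}=o(\theta_k)$,
\[
h(\mu_k)-\beta_k\mu_k(\varphi+\psi)\geq\theta_k\big(\rho_k(c^k)-o(1)\big)-\beta_ke .
\]
On the other hand, $C_0n_k\ell_k^d\leq\beta_k/4$ for large $k$. So item 2 of that lemma and \eqref{eq:penalization} give
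\[
h(\mu_k)-\beta_k\mu_k(\varphi+\psi)\leq\theta_k\big(\mu_k(\rho_k\circ\mathbf c)+o(1)\big)-\beta_k\mu_k(\bar\psi\circ\mathbf c)-\tfrac14\beta_k\mu_k(\varphi).
\]
Combining the two bounds and dividing by $\theta_k$, we obtain
\[
\int\Big[\rho_k(c^k)-\rho_k(\mathbf c(x))+\frac{\beta_k}{\theta_k}\big(\bar\psi(\mathbf c(x))-e\big)\Big]d\mu_k(x)+\frac{\beta_k}{4\theta_k}\mu_k(\varphi)\leq o(1).
\]
The integrand is zero when $\mathbf c(x)|_k=c^k|_k$. At the other points with $\mathbf c(x)\in E$ it is at least $1$. When $\mathbf c(x)\notin E$ it is at least $\gamma\beta_k/\theta_k-2^k$, which exceeds $1$ for large $k$ by \eqref{eq:growth} and $2^k\leq n_k$. Therefore
\[
\mu_k(\varphi)\to0\qquad\text{and}\qquad\mu_k\{x:\mathbf c(x)|_k\neq c^k|_k\}\to0 .
\]
By item 1 of Lemma~\ref{lem:estimates}, $\mu_k(\chi)-\nu_{c^k}(\chi)\to0$ for every locally constant $\chi$. Thus $\mu_k\to\nu_{P(g)}$ along every subsequence $k\to+\infty$ on which $g_k\to g$.

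Along $k=2^j-1$ we have $g_k\to1^\infty$, and along $k=2^j$ we have $g_k\to0^\infty$. This proves item 1 with $X_A:=X_{P(1^\infty)}$ and $X_B:=X_{P(0^\infty)}$. For $c\in E$, the integers $k=2^j+\sum_{i\leq j}c_i2^{i-1}$ give $g_k\to c=P(c)$, which proves item 2. If $Y=X$ and $\psi$ depends only on $\Lambda_1$, then $E=\Omega$ by Lemma~\ref{lem:sum}, which proves item 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
It suffices to approximate a locally constant $f$. Fix $\epsilon>0$ and two letters $0,1\in\cA$. Put $e:=\min_\mu\mu(f)$ and $f_q:=q^{-d}\sum_{u\in Q_q}f\circ\sigma^u$.

If $x$ and $y$ agree on $Q_q$, then $|f_q(x)-f_q(y)|=O(1/q)$. Taking for $y$ the periodic repetition of $x|_{Q_q}$ shows that $f_q\geq e-O(1/q)$ everywhere. Integrating against a minimizing measure shows that $f_q\leq e$ somewhere. Changing one letter changes $f_q$ by $O(q^{-d})$. So we can fix a power of two $q\geq2$ and a pattern $p$ on $Q_q$, with $0$ at its lower corner, such that $f_q\leq e+\epsilon$ on the cylinder of $p$.

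We now recode $X$ over $\cA$. For large $k$, the side $\ell_k$ is a multiple of $q$. Cut each $k$-block of a configuration of $X$ into cubes of side $q$, and replace every cube by $p$, with two exceptions at fixed places in the block.
\begin{itemize}
\item In one array of $3^d$ cubes, the central cube is filled with $1$ and the others with $0$.
\item Another $\lceil\log_2|T_k|\rceil$ cubes spell the tile of the block. Each is filled with $0$, except for one bit at a fixed site other than its lower corner.
\end{itemize}
In the recoded configuration, any cube of side $q$ filled with $1$ contains the lower corner of one of the cubes above, necessarily a central one. It then lies in the corresponding array, so it equals that central cube. Hence the grid of $k$-blocks and their tiles can be recovered, and the recoding is a conjugacy from $X$ onto an SFT $Y\subset\Sigma^d(\cA)$.

Since $\log|T_k|=O(n_k^3)=o(\ell_k)$, the proportion of exceptional cubes tends to zero. Choosing first $k$ and then $L$ large, we obtain
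\[
f_L\leq e+3\epsilon\ \text{ on }Y,\qquad f_L\geq e-\epsilon\ \text{ everywhere}.
\]
Let $\varphi'$ be a penalty for $Y$ with values in $\{0,1\}$. Then $\varphi'':=\max(f_L-e-3\epsilon,0)+\epsilon\varphi'$ is also a penalty for $Y$. Put
\[
\varphi:=(f-f_L)+e+3\epsilon+\varphi''.
\]
We have $0\leq\varphi-f\leq5\epsilon$, and $\mu(\varphi)=e+3\epsilon+\mu(\varphi'')$ for every $\mu$. So $\varphi+\psi$ and $\varphi''+\psi$ have the same equilibrium measures and the same minimizing measures, for every $\psi$. We conclude by Theorem~\ref{thm:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take $\Omega=\{0^\infty\}$ and $\varphi=\varphi_0$. We have seen that $X$ has a unique invariant measure $\nu$ and that its configurations have no non-zero period. Extend a valid pattern on $\Lambda$ arbitrarily to a configuration. Its faults in $\Lambda$ lie in $\partial\Lambda$. Let $\psi$ be the indicator function of the cylinder of a pattern $p$. The number of occurrences of $p$ inside $\Lambda$ differs from $\sum_{u\in\Lambda}\psi\circ\sigma^u$ by $O(|\partial\Lambda|)$. By Lemma~\ref{lem:sum}, this sum is $\nu(\psi)|\Lambda|+O(|\partial\Lambda|)$, with constants depending only on $p$. This is the strict boundary property.

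If $\|\psi\|_*<1/(2C_0)$, item 1 of Lemma~\ref{lem:estimates} gives $\mu(\varphi+\psi)\geq\nu(\varphi+\psi)+\frac12\mu(\varphi)$ for every $\mu$. A minimizing measure therefore has $\mu(\varphi)=0$, and so equals $\nu$.
\end{proof}

We end by checking that the restrictions on $\psi$ in Theorem~\ref{thm:main} are needed. The first part is the standard argument for generic uniqueness, see~\cite{Jenkinson}.

\begin{proposition}\label{prop:sharp}
Let $\varphi$ be any locally constant potential. There are continuous potentials $\psi$ with $\|\psi\|_*$ arbitrarily small, and locally constant potentials $\psi$ with $\|\psi\|_\infty$ arbitrarily small, such that $\varphi+\psi$ has a unique minimizing measure. The equilibrium measures of $\varphi+\psi$ then converge.
\end{proposition}

\begin{proof}
The closure of the locally constant functions for $\|\cdot\|_*$ is a separable Banach space. On it, $\psi\mapsto\min_\mu\mu(\varphi+\psi)$ is concave and continuous, hence G\^ateaux differentiable on a dense set by Mazur's theorem. At a point of differentiability, all minimizing measures agree on locally constant functions, so they are equal. For the second assertion, repeat the proof of Theorem~\ref{thm:dense} with $f=\varphi$, taking for $Y$ the orbit of the periodic repetition of $p$.
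\end{proof}

\appendix
\section{Computability results}

\begin{proof}[Proof of Proposition~\ref{prop:rules}]
We follow the method of \cite[Section~2]{DRS}. We first define rules for an arbitrary program, and then choose the program.

\emph{Codes of tiles.} Let $\mathcal B:=\{0,1\}^{2d+1}$. A tile of level $k$, built with $n\geq2^k$ in place of $n_k$, is coded by a string of length $n^3$ over $\mathcal B$, viewed as $2d+1$ binary tracks. The first $2d$ tracks hold the colours, in a fixed format that begins with the word of the tile. The last track holds the label of a hot tile and is zero for a cold tile. All tracks are padded with zeros. For fixed $m$ and large $n$ everything fits, since a colour has $O(n)$ bits and a label has at most $n^22^k\leq n^3$ bits.

\emph{The rules of a program.} Let $p$ be the binary code of a deterministic one-tape Turing machine whose tape alphabet consists of $\mathcal B$, the symbols $0,1,\#$ and a blank. Let $n$ be large in terms of $p$, let $2^k\leq n$, and put $N:=2^n$ and $w:=(10dn)^3$. The value of an edge has three layers. For $c\in W_k$, the sets $V_I^c$ express the following local conditions.
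\begin{enumerate}
\item \emph{Wires.} For $1\leq i\leq w$ call $h_i:=(i,i,1,\dots,1)$ a \emph{hub}. In the first layer, each of the $2d$ half-lines issuing from $h_i$ along the axes carries one constant bit, up to and including the edge that leaves the box. These $2d$ bits and one further free bit form a symbol $\tau_i\in\mathcal B$. For $i\leq k$, the hub requires the $2d$ bits to equal $c_i$.
\item \emph{Input.} In the second layer, $\tau_i$ is carried from $h_i$ in direction $e_2$ to the site $(i,w+1,1,\dots,1)$.
\item \emph{Computation.} In the third layer, the rectangle
\[
\llbracket1,N-2\rrbracket\times\llbracket w+1,N-2\rrbracket\times\{1\}^{d-2}
\]
carries the space-time diagram of $p$ on the input
\[
\tau_1\cdots\tau_w\,\#\,p\,\#\,1^{10dn}\,\#\,1^{k+1}.
\]
As usual, vertical edges carry the contents of tape cells, including the state of the head, and each horizontal edge carries the contents of the two adjacent cells. The part of the input after $\tau_w$ is prescribed by the rules of the bottom row. A halted machine stays unchanged, and in the top row the head must be in the accepting state.
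\item In each layer, every edge not mentioned above has value zero.
\end{enumerate}
The number $m$ of bits needed on an edge depends only on $p$ and $d$. With these rules, Section~\ref{sec:tiles} defines a tile set $T(p,n,k)$.

A solution determines the string $\tau=\tau_1\cdots\tau_w$ and is determined by it. The edges leaving the box through the face $\pm j$ display the corresponding track of $\tau$, at the same places for both signs. A site on that face meets no non-zero edge except on a wire parallel to $e_j$, and a site on two faces meets none.

\emph{Choice of the program.} There is a single machine $\mathcal M$ which, on input $\tau\,\#\,p\,\#\,1^n\,\#\,1^k$ with $p,n,k$ as above, decides whether $\tau$ is the code of a tile of $T(p,n,k)$. For a hot tile, it checks the format, the counter and the length of the label. For a cold tile, it reads the address, runs through the possible values of $a,b,z$, or of $\alpha,\omega$, and compares $\tau$ with the resulting tiles. Testing whether $z\in V_I^c$ only requires comparing coordinates with $w$ and $N$, computing one symbol of the prescribed input, and consulting the transition table in $p$. The machine $\mathcal M$ never runs $p$. For each fixed $p$, its running time is bounded by a polynomial in $n$, uniformly over $k$ with $2^k\leq n$. We may assume that it never moves to the left of its first cell.

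Now let $p$ be the code of $\mathcal M$ itself. This fixes $m$ and $K$. Choose $n_0$ so that $4K\leq2^{n_0}$ and so that, for all $n\geq n_0$ and $2^k\leq n$, the codes and the layout above fit, and $\mathcal M$ halts within the rectangle on every input appearing in condition 3. This is possible because the sides of the rectangle grow exponentially in $n$, while the running time is polynomial.

Put $T_k:=T(p,n_k,k)$. Since $n_{k+1}=10dn_k$, a string $\tau$ comes from a $c$-solution of level $k$ exactly when it is the code of a tile of $T_{k+1}$ whose word begins with $c$. This gives the bijection, and its two properties were checked above.
\end{proof}

\end{document}
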